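# The exact arithmetic conditions for invariant circles of analytic twist maps and for convergence of Lindstedt series

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an invariant circle of an integrable twist map with non-Brjuno rotation number can be destroyed by an arbitrarily small analytic potential: the perturbed map has no invariant circle, of any regularity, with that rotation number. This closes the gap between the Brjuno condition and Forni's destruction theorem. We also find, for any number of frequencies, a necessary and sufficient arithmetic condition for Kolmogorov's theorem with analytic dependence on the perturbation parameter. It coincides with the Brjuno–Rüssmann condition for two frequencies and is strictly weaker for three or more.

## 1. Introduction

### 1.1. Invariant circles

Let $A_r=\{z\in\mathbb C:|\operatorname{Im}z|<r\}$, and let $\|\cdot\|_r$ be the supremum norm on $A_r$. We identify circle homeomorphisms with increasing lifts commuting with $x\mapsto x+1$, and write $R_\alpha(x)=x+\alpha$.

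A *generating function* is a $C^2$ function $S$ on $\mathbb R^2$ such that $S(x+1,x'+1)=S(x,x')$ and $-\partial_1\partial_2S$ lies between two positive constants. It defines an exact symplectic twist map $f_S$ of the cylinder by $y=-\partial_1S$, $y'=\partial_2S$. For periodic $V$, we write $S+V$ for $S(x,x')+V(x)$. An *invariant circle* is any homotopically nontrivial invariant simple closed curve.

For irrational $\alpha$ with convergents $p_n/q_n$, put
$$B(\alpha)=\sum_{n\ge0}\frac{\log q_{n+1}}{q_n}.$$
The best previous results on analytic perturbations of integrable twist maps are the following.

* If $B(\alpha)<\infty$, the circle of rotation number $\alpha$ persists (Rüssmann [Rü]; Gentile [Ge] gives a direct proof for maps).
* If $\limsup q_n^{-1}\log q_{n+1}>0$, it can be destroyed (Forni [Fo]). This followed Mather's theorem [M2] for Liouville numbers in the $C^\infty$ category.
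* If $B(\alpha)=\infty$, the analytic *conjugacy to a rotation* can be destroyed (Bounemoura [Bo], using Yoccoz's circle maps [Yo]). In these examples the circle survives and is analytic.

It remained open whether some invariant circle must survive when the Brjuno series diverges but its terms tend to zero; see [Bo, §4]. Optimality of the Brjuno condition for twist maps is a conjecture attributed in [Ge] to MacKay [Mac].

**Theorem A.** *Let $\alpha$ be irrational.*

1. *Suppose $B(\alpha)=\infty$. Suppose $f_S$ has an invariant circle whose dynamics in the coordinate $x$ is $g_0=uR_\alpha u^{-1}$, with $u$ a real-analytic diffeomorphism, and that $S$ is real-analytic near the graph of $g_0$. Then, for some $r>0$, there are real trigonometric polynomials $V$ with $\|V\|_r$ arbitrarily small such that $f_{S+V}$ has no invariant circle of rotation number $\alpha$.*
2. *In the integrable case $S=S_0(x'-x)$, statement 1 holds for every $r>0$.*
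3. *If $S=\frac12(x'-x)^2$ and $B(\alpha)<\infty$, then for every $r>0$ the circle is destroyed by a trigonometric polynomial with $\|V\|_r\le C_re^{-B(\alpha)/50}$, where $C_r$ depends only on $r$.*

Together with [Rü, Ge], this gives a complete answer: **an irrational invariant circle of an analytic integrable twist map survives all small analytic exact perturbations, even as a merely continuous curve, if and only if its rotation number is a Brjuno number.**

### 1.2. Any number of frequencies

Let $d\ge2$, and let $\omega\in\mathbb R^d$ have rationally independent coordinates. For $k\in\mathbb Z^d\setminus\{0\}$ put
$$w(k)=\max\{0,-\log|k\cdot\omega|\}.$$
Kolmogorov's theorem holds under the Brjuno–Rüssmann condition [Rü]
$$\int_1^\infty\max_{0<|k|\le K}w(k)\,\frac{dK}{K^2}<\infty,\tag{BR}$$
where $|\cdot|$ is the Euclidean norm. For $d\ge3$, the known necessary condition is $w(k)=o(|k|)$ [Be, Bo]. Yoccoz expected (BR) not to be necessary in that case (see [Bo]). Argentieri and Corsi [AC] give a weaker sufficient condition for linearizing torus diffeomorphisms. The optimal condition has remained unknown; see [CGP, Appendix B] and [C+].

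**Definition.** The vector $\omega$ is *convex Brjuno* if there are norms $N_1\ge N_2\ge\cdots$ on $\mathbb R^d$, tending to zero, such that
$$N_n(k)-N_{n+1}(k)\ge1\quad\text{for all }k\in\mathbb Z^d\text{ with }0<|k\cdot\omega|\le e^{-n}.\tag{CB}$$

For a real-analytic function $V$ on $\mathbb T^d=\mathbb R^d/2\pi\mathbb Z^d$, the *Lindstedt series* is the formal solution $h=\sum_{n\ge1}\varepsilon^nh_n$, with smooth coefficients of mean zero, of
$$\partial_\omega^2h=\varepsilon\nabla V(\theta+h),\qquad\partial_\omega=\omega\cdot\partial_\theta.\tag{1.1}$$
It is unique if it exists. We say it *converges* if it exists and $\sup_{\mathbb T^d}|h_n|\le C^n$ for some $C$.

**Theorem B.** *The following are equivalent.*

1. *The vector $\omega$ is convex Brjuno.*
2. *Let $H_0(I)+\varepsilon H_1(\theta,I)$ be any real-analytic Hamiltonian near $\mathbb T^d\times\{0\}$ with $\nabla H_0(0)=\omega$ and $\det\nabla^2H_0(0)\ne0$. Then the torus $I=0$ continues, for small $\varepsilon$, to an invariant torus of frequency $\omega$ whose linearizing parametrization is jointly analytic in $(\theta,\varepsilon)$.*
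3. *The Lindstedt series converges for every real-analytic $V:\mathbb T^d\to\mathbb R$.*

**Theorem C.** *Condition (BR) implies (CB). The two are equivalent for $d=2$. For every $d\ge3$ there are convex Brjuno vectors that violate (BR).*

### 1.3. Scope and sources

In Theorem A the perturbation is chosen, so the theorem does not settle the corresponding question for the standard family itself. In Theorem B, failure of (CB) gives divergence of the series. We do not prove absence of all invariant tori for $d\ge3$.

The proof of Theorem A uses Herman's formula [He] to turn circle maps into twist maps, and a bump perturbation in the manner of Mather and Forni. Its main new ingredient is a circle map whose resonance at a convergent $p/q$ is far stronger than $|q\alpha-p|$. The construction is inspired by [Yo] but does not use its results. It relies on Shishikura's principle [Sh] of limiting the visits of orbits to the non-conformal region. The standard facts on quasiconformal maps that we use are in [Ah].

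In Theorem B, splitting modes by the size of their divisors comes from renormalization methods such as [KK], and direction-dependent loss of analyticity appears in [AC]. The necessity proof extends the positivity argument for the semistandard map [Mar, Da], and uses polynomial dependence on a parameter as in [PM].

Sections 2–4 prove Theorem A. Sections 5–7 are independent of them and prove Theorems B and C.

## 2. Circle maps with a strong resonance

Given a convergent $p/q$ of $\alpha$, put $\Lambda=|q\alpha-p|^{-1/25}$, and let $P^t$ be the flow of
$$\dot\theta=\Lambda^{-2}\sin(2\pi q\theta).\tag{2.1}$$

**Proposition 1.** *There is an absolute constant $C_1$ with the following property. If $R\ge C_1$ and $B(\alpha)\ge50\pi R+C_1$, there are a convergent $p/q$ and a real-analytic circle diffeomorphism $\psi$ such that*
$$\Lambda\ge\max(R,q^{10}),\qquad\Lambda^{-1}\le\psi'\le\Lambda,$$
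*and $g=\psi\circ(P^1+p/q)\circ\psi^{-1}$ extends to an injective holomorphic map on $A_{R/2-1}$.*

We shall modify the rotation in a nested sequence of strips. Each strip has thin fingers that reach outside $A_R$. Orbits that meet a non-holomorphic region soon leave $A_R$ through a finger, and this allows us to straighten the map on $A_R$.

*Proof.* Let $C_0$ be a sufficiently large absolute constant. The constants $c,C$ below are absolute and independent of $C_0$.

**Step 1: selecting convergents.** Put $\Lambda_n=|q_n\alpha-p_n|^{-1/25}$, so that $\frac12\Lambda_n^{25}\le q_{n+1}\le\Lambda_n^{25}$. Keep only the convergents with $\Lambda_n\ge C_0q_n^{10}$. Since $q_n$ grows at least exponentially, the others contribute a uniformly bounded amount to $B(\alpha)$.

Renumber the retained data as $p_j,q_j,\Lambda_j$, $j\ge1$. If $C_1$ is large, then
$$q_{j+1}\ge\tfrac12\Lambda_j^{25},\qquad\sum_j\frac{q_j^2}{\Lambda_j}\le\frac2{C_0},\qquad\sum_j\frac{\log\Lambda_j}{2\pi q_j}>R+10.\tag{2.2}$$
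Define
$$\delta_1=R+10,\qquad\delta_{j+1}=\delta_j-\frac5{q_j}-\frac{\log\Lambda_j}{2\pi q_j}.$$
By (2.2) there is a first index $J$ with $\delta_{J+1}<1/q_J$. Then
$$\delta_j\ge10/q_j\ \ (j\le J),\qquad e^{2\pi q_J\delta_J}\le C\Lambda_J,\qquad R\le C\log\Lambda_J\le\Lambda_J.\tag{2.3}$$
The last estimate follows by summing the decrements of $\delta_j$.

**Step 2: nested strips.** Fix $j<J$, and write $q,\delta,\Lambda$ for $q_j,\delta_j,\Lambda_j$. Set
$$s=e^{-2\pi(q\delta-5)},\qquad t=\Lambda s=e^{-2\pi q\delta_{j+1}}\le e^{-2\pi},\qquad\rho=\frac{t-s}{1-ts}\in(0,t).$$
The Möbius map $M(\zeta)=(\zeta-\rho)/(1-\rho\zeta)$ preserves the unit circle, satisfies $M(t)=s$, and maps $\{t<|\zeta|<1/t\}$ into $\{s<|\zeta|<1/s\}$. Define its lift $\varphi_j$ on $\overline{A_{\delta_{j+1}}}$ by
$$e^{2\pi iq\varphi_j(z)}=M(e^{2\pi iqz}),\qquad\varphi_j(0)=0.$$
This map is holomorphic, injective and real on $\mathbb R$. It commutes with translation by $1/q$, and
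$$\varphi_j(A_{\delta_{j+1}})\subset A_{\delta-5/q},\qquad\varphi_j(i\delta_{j+1})=i(\delta-5/q).\tag{2.4}$$
Differentiation gives $\varphi_j'=v_j\circ\varphi_j$, where
$$v_j(z)=\frac{1+\rho^2+2\rho\cos2\pi qz}{1-\rho^2}.$$
We have $\frac12\le v_j\le2$ on $\mathbb R$. Since $\rho e^{2\pi q\delta}\le e^{10\pi}\Lambda$, we also have $|v_j|\le C\Lambda$ on $A_\delta$.

Put $u_1=\mathrm{id}$ and $u_{j+1}=u_j\circ\varphi_j$. Each $u_j$ is injective on $A_{\delta_j}$, and the domains $U_j=u_j(A_{\delta_j})$ decrease.

We claim that for each $j\le J$ there is an open square $Q_j\subset A_{\delta_j}$, of side $10/q_j$ and with top side on $\operatorname{Im}z=\delta_j$, such that
$$u_j(Q_j)\cap A_R=\varnothing.\tag{2.5}$$
Any such square works for $j=1$. Given $Q_j$, use (2.4) to choose a point of $i\delta_{j+1}+q_j^{-1}\mathbb Z$ whose image under $\varphi_j$ is within $1/(2q_j)$ of the centre of $Q_j$. Take this point as the midpoint of the top side of $Q_{j+1}$. The diameter of $\varphi_j(Q_{j+1})$ is at most $C\Lambda_j/q_{j+1}<1/q_j$. Hence $\varphi_j(Q_{j+1})\subset Q_j$, which proves the claim.

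Property (2.5) also holds for the integer translates of $Q_j$ and their complex conjugates. We call all these squares *windows of level $j$*.

**Step 3: modifying the rotation.** Put $\eta_j=\alpha-p_j/q_j$ and
$$Z_j=\eta_jv_j\quad(j<J),\qquad Z_J=\Lambda_J^{-2}\sin(2\pi q_Jz).$$
Fix $j\le J$ and again drop the index. By Step 2 and (2.3), $|Z|\le C/\Lambda$ on $A_\delta$.

Choose a smooth even function $\chi$ with values in $[0,1]$ and $|\chi'|\le Cq$, equal to $1$ on $[0,\delta-3/q]$ and to $0$ on $[\delta-2/q,\infty)$. The planar vector field
$$X(z)=\eta+\chi(\operatorname{Im}z)(Z(z)-\eta)$$
is $1/q$-periodic and satisfies $|X|\le C/\Lambda$ and $\|DX\|\le Cq/\Lambda$. Let $G_j$ be its time-one map followed by translation by $p/q$.

The diffeomorphism $G_j$ preserves $A_\delta$ and equals $R_\alpha$ where $|\operatorname{Im}z|\ge\delta-2/q$. Its dilatation is at most $e^{Cq/\Lambda}$, and it is holomorphic outside the *collar*
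$$\mathcal C_j=\{\delta-4/q<|\operatorname{Im}z|<\delta-1/q\}.$$
Moreover,
$$|G_j^n(z)-z-np/q|\le\frac{Cq}{\Lambda}\le\frac1{10q}\qquad(0\le n\le q).\tag{2.6}$$
Since $p$ and $q$ are coprime, this gives the following exit property.

**(E)** If $\delta-8/q\le|\operatorname{Im}z|\le\delta-1/q$, then $G_j^n(z)$ lies in a window of level $j$ for some $0\le n<q$.

For $j<J$, the identity $\varphi_j'=v_j\circ\varphi_j$ and (2.4) give $G_j\circ\varphi_j=\varphi_j\circ R_\alpha$.

Start with $F_0=R_\alpha$. Let $F_j$ equal $u_jG_ju_j^{-1}$ on $U_j$ and $F_{j-1}$ elsewhere. Inductively, $F_{j-1}=u_jR_\alpha u_j^{-1}$ on $U_j$. The two definitions therefore agree near $\partial U_j$, and $F_j$ is a diffeomorphism of $\mathbb C$.

The map $F=F_J$ commutes with $z\mapsto z+1$ and with complex conjugation. It is holomorphic outside the sets $u_j(\mathcal C_j)$.

**Step 4: straightening.** If $z\in\mathcal C_j$, then by (2.6) its first $q_j$ iterates under $G_j$ stay outside $A_{\delta_j-5/q_j}$. By (2.4), later modifications do not affect them. Thus (E) and (2.5) show that the $F$-orbit of $u_j(z)$ reaches the complement of $A_R$ in fewer than $q_j$ steps. Consequently, *an orbit segment contained in $A_R$ has at most $q_j$ points in $u_j(\mathcal C_j)$.*

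Let $n(z)\ge0$ be the first time at which the $F$-orbit of $z$ is outside $A_R$. Let $\mu(z)$ be the Beltrami coefficient at $z$ of the iterate $F^{n(z)}$, and put $\mu(z)=0$ if $n(z)=\infty$. The corresponding dilatation is at most
$$\exp\Big(C\sum_jq_j^2/\Lambda_j\Big)\le2.$$
On $A_R$ we have $F^*\mu=\mu$. This follows from the definition when $n(z)<\infty$. When $n(z)=\infty$, it holds because the orbit meets no collar.

By the measurable Riemann mapping theorem there is a 2-quasiconformal homeomorphism $H$ of $\mathbb C$ with coefficient $\mu$ that fixes $0$ and $1$. By uniqueness, it commutes with $z\mapsto z+1$ and with conjugation. The map $g=HFH^{-1}$ is injective and holomorphic on $H(A_R)$.

The annulus $H(\{0<\operatorname{Im}z<R\})/\mathbb Z$ has modulus at least $R/2$. By Grötzsch's estimate it contains all points of positive height less than $R/2-(\log4)/(2\pi)$. Hence $H(A_R)\supset A_{R/2-1}$.

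Take $p/q=p_J/q_J$ and $\psi=H\circ u_J$. On $\mathbb R$ we then have $g=\psi\circ(P^1+p/q)\circ\psi^{-1}$.

**Step 5: estimating $\psi'$.** A $G_J$-orbit starting in $A_{1/q}$ cannot reach $\mathcal C_J$ without first entering the band $\delta_J-8/q\le|\operatorname{Im}z|\le\delta_J-7/q$. By (E) and (2.6), it then visits a window before reaching the collar. Therefore $\mu=0$ on $u_J(A_{1/q})$, and $\psi$ is holomorphic and injective on $A_{1/q}$.

On $\mathbb R$ we have $u_J'\ge2^{1-J}\ge1/q$. The Hölder estimate for the 2-quasiconformal map $H^{-1}$ gives
$$cq^{-4}\le\psi(\theta+1/(2q))-\psi(\theta)\le1.$$
Koebe's distortion theorem on the disc of radius $1/q$ about $\theta$ now gives $cq^{-3}\le\psi'(\theta)\le Cq$. Since $\Lambda\ge C_0q^{10}$, the proof is complete. ∎

## 3. A variational obstruction

Keep the notation (2.1), with $|q\alpha-p|=\Lambda^{-25}$ and $q\le\Lambda^{1/10}$. The fixed points of $P^t$ form the set $\mathcal Z=\frac1{2q}\mathbb Z$. They are alternately repelling and attracting. Let $\mathcal M=\frac1{4q}+\mathcal Z$ be the set of midpoints, and put
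$$h=e^{-\Lambda^9},\qquad h_0=he^{-\Lambda/2}.$$

**Proposition 2.** *Suppose that the functions $\mathcal L(\theta,\theta')$ and $W(\theta)\ge0$ satisfy*
$$4\Lambda^{-3}\Delta^2\le\mathcal L(\theta,\theta')\le\tfrac14\Lambda^3\Delta^2,\qquad\Delta=\theta'-p/q-P^1\theta,\tag{3.1}$$
$$W\ge h\text{ on }\mathcal M,\qquad W(\theta)\le h_0\text{ if }\operatorname{dist}(\theta,\mathcal M)\ge\tfrac14\Lambda^{-2}.\tag{3.2}$$
*If $\Lambda$ exceeds an absolute constant, there is no circle homeomorphism $F$ of rotation number $\alpha$ all of whose orbit segments minimize, with fixed endpoints, the action*
$$\mathcal A=\sum_{i=0}^{m-1}\mathcal L(\theta_i,\theta_{i+1})+\sum_{i=1}^{m-1}W(\theta_i).$$

*Proof.* Suppose that $F$ exists. After reflecting $\theta\mapsto-\theta$ if necessary, assume $\alpha>p/q$. Then $\Phi=F^q-p$ has rotation number $\Lambda^{-25}$, so its orbits are strictly increasing.

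Describe configurations by $s_i=\theta_i-ip/q$, and put $\Delta_i=s_{i+1}-P^1s_i$. Since $\mathcal M$ is invariant under translation by $1/q$, the conditions in (3.2) can be tested on $s_i$. We use (3.1) only with the weaker constants $\Lambda^{-3}$ and $\Lambda^3$.

For $|t|\le q$ we have $\frac12\le(P^t)'\le2$. Hence an $F$-orbit segment of length $nq$ starting at $\theta$ satisfies
$$\sum_{j<n}|\Phi^{j+1}\theta-P^q\Phi^j\theta|\le2\sum_{i<nq}|\Delta_i|\le2(nq\Lambda^3\mathcal A)^{1/2}.\tag{3.3}$$
Put $\kappa=h^{1/2}e^{-\Lambda/8}$, so that $h_0/\kappa^2=\kappa^2/h=e^{-\Lambda/4}$.

**Step 1: orbits spend a long time within $\kappa$ of one fixed point.** Consider an interval $I=z\pm[s,2s]$, with $z\in\mathcal Z$ and $\kappa/2\le s\le1/(8q)$. On $I$, the displacement $P^q\theta-\theta$ has constant sign and absolute value at least $\Lambda^{-2}s$.

Suppose that $\theta,\Phi\theta,\dots,\Phi^n\theta\in I$, where $n=\lceil\Lambda^{11}\rceil$. Comparison with the configuration having $s_i=z$ at all interior times gives
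$$\mathcal A\le20\Lambda^3s^2+nqh_0\le21\Lambda^3s^2.$$
By (3.3),
$$n\Lambda^{-2}s\le s+10\Lambda^3\sqrt{nq}\,s.$$
This is false for large $\Lambda$: the left side is at least $\Lambda^9s$ and the right side is $O(\Lambda^{8.55}s)$. So $I$ contains at most $\lceil\Lambda^{11}\rceil$ points of any $\Phi$-orbit.

At most $\Lambda^{10}$ such intervals cover the points of $[0,1]$ at distance at least $\kappa$ from $\mathcal Z$. The orbit of $0$ has at least $\Lambda^{25}-1$ points in $[0,1]$. Thus, for some $z\in\mathcal Z$, it has at least $\Lambda^{24}$ points in $(z-\kappa,z+\kappa)$. By monotonicity, every $\Phi$-orbit has at least $\Lambda^{24}-1$ points there.

We may assume that $z$ is attracting. Otherwise let $\sigma(\theta)=1/(2q)-\theta$, and replace $F$, $\mathcal L(\theta,\theta')$, $W$ by $\sigma F^{-1}\sigma$, $\mathcal L(\sigma\theta',\sigma\theta)$, $W\circ\sigma$. Since $\sigma P^t\sigma=P^{-t}$, this preserves the hypotheses with the weaker constants, and it exchanges the two types of fixed point. Translating by a multiple of $1/q$, we may take $z=1/(2q)$.

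**Step 2: a cheap competitor.** Let $\xi=1/(4q)$. For $0\le\theta<\xi$, let $n$ be the last time at which $|\Phi^n\theta-z|<\kappa$. Then $\Lambda^{23}\le n\le\Lambda^{25}$. Let $\mathcal A(\theta)$ be the action of the corresponding $F$-orbit segment of length $nq$.

Compare this segment with the configuration having the same endpoints and
$$s_i=P^{\,i-\lfloor nq/2\rfloor+1/2}(\xi)\qquad(0<i<nq).$$
The flow times are half-integers, so all these points are at distance at least $\frac14\Lambda^{-2}$ from $\mathcal M$. The formula
$$\tan(\pi qP^t\xi)=e^{2\pi q\Lambda^{-2}t}$$
shows that $s_1$ is within $\kappa$ of $0$, and that $P^1s_{nq-1}$ is within $\kappa$ of $z$. Only the first and last $\Delta_i$ can be nonzero. Therefore
$$\mathcal A(\theta)\le\Lambda^3\big((2\theta+\kappa)^2+4\kappa^2\big)+nqh_0\le\Lambda^4(\theta^2+\kappa^2).\tag{3.4}$$

**Step 3: contradiction.** Apply (3.4) with $\theta=0$, and (3.3) to the first $q$ steps of that orbit. This gives
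$$0<\Phi(0)\le2(q\Lambda^7)^{1/2}\kappa\le\Lambda^4\kappa.$$
The backward $\Phi$-orbit of $\xi$ contains a point $\theta\in[0,\Phi(0))$. The segment starting at this point passes through $\xi$ at an interior time, so $\mathcal A(\theta)\ge h$. But (3.4) gives $\mathcal A(\theta)\le2\Lambda^{12}\kappa^2<h$. ∎

## 4. Proof of Theorem A

We use two classical facts [He, MF]. Every invariant circle of a twist map is a Lipschitz graph (Birkhoff). Every orbit segment on such a graph minimizes the action with fixed endpoints.

For a circle diffeomorphism $g$, define $V_g$ by Herman's formula
$$V_g'(x)=-\partial_2S(g^{-1}x,x)-\partial_1S(x,gx),\qquad V_g(0)=0.\tag{4.1}$$
The integral of the right side over a period is $-\int_0^1\frac d{dx}S(x,gx)\,dx=0$, so $V_g$ is periodic. If $U'(x)=\partial_2S(g^{-1}x,x)$, differentiation verifies that
$$S(x,x')+V_g(x)=L_g(x,x')+U(x')-U(x)+\text{const},\tag{4.2}$$
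where
$$L_g(x,x')=\int_{gx}^{x'}\int_x^{g^{-1}s}\big(-\partial_1\partial_2S(t,s)\big)\,dt\,ds.$$
Thus $L_g$ is comparable to $(x'-gx)^2$, with constants depending only on $S$ and on upper and lower bounds for $g'$.

Take $g$ and $\psi$ from Proposition 1, with $R$ large. By univalence, $g''/g'$ is bounded by an absolute constant on $A_{R/2-2}$. It is periodic with mean zero, so it is $O_r(e^{-\pi R})$ on every fixed strip $A_r$. Also, $g'$ has mean one, and $g(x)-x$ takes the value $p/q$ on $\mathbb R$. For $R$ large in terms of $r$, it follows that
$$\|g-R_{p/q}\|_r+\|g^{-1}-R_{-p/q}\|_r\le C_re^{-\pi R}.\tag{4.3}$$
Moreover $|\alpha-p/q|\le R^{-25}$.

Put $\tilde g=ugu^{-1}$ and $\tilde\psi=u\circ\psi$, taking $u=\mathrm{id}$ in cases 2 and 3.

* In case 1, $\tilde g^{\pm1}\to g_0^{\pm1}$ on a fixed strip as $R\to\infty$, and $V_{g_0}=0$. Hence $\|V_{\tilde g}\|_{2r}\to0$ for some fixed $r>0$.
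* In case 2, $V_g'=S_0'(gx-x)-S_0'(x-g^{-1}x)$, so the same holds for every $r$.
* In case 3, $V_g'=g+g^{-1}-2\,\mathrm{id}$, so $\|V_g\|_{2r}\le C_re^{-\pi R}$.

The function $\mathcal L(\theta,\theta')=L_{\tilde g}(\tilde\psi\theta,\tilde\psi\theta')$ lies between $c\Lambda^{-2}\Delta^2$ and $C\Lambda^2\Delta^2$, with $c,C$ depending only on $S$ and $u$. Since $\Lambda\ge R$, it satisfies (3.1) for large $R$.

Let $N=\lceil\Lambda^{15/2}\rceil$ and
$$b(x)=h\sum_{\xi\in\mathcal M\cap[0,1)}\cos^{2N}\pi(x-\tilde\psi\xi).$$
Then $b\ge0$, and $b\ge h$ on $\tilde\psi(\mathcal M)$. If $\operatorname{dist}(\theta,\mathcal M)\ge\frac14\Lambda^{-2}$, then $\tilde\psi\theta$ is at distance at least $c\Lambda^{-3}$ from $\tilde\psi(\mathcal M)$. In that case
$$b(\tilde\psi\theta)\le2qh\,e^{-c\Lambda^{3/2}}\le h_0/2.$$
For large $R$ we also have $\|b\|_r\le2qh\,e^{2\pi rN}\le e^{-\Lambda^8}$.

Choose a real trigonometric polynomial $T$ with $\|T-V_{\tilde g}\|_r\le h_0/4$, and set
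$$V=T+h_0/4+b.$$
Then $W=(V-V_{\tilde g})\circ\tilde\psi$ is nonnegative and satisfies (3.2). By (4.2), the action of $S+V$ in the coordinate $\theta=\tilde\psi^{-1}(x)$ differs from $\mathcal A$ only by constants and endpoint terms. Proposition 2 therefore excludes every invariant circle of rotation number $\alpha$.

Finally, $\|V\|_r\le\|V_{\tilde g}\|_r+e^{-\pi R}$. Letting $R\to\infty$ proves statements 1 and 2.

For statement 3, take $R=(B(\alpha)-C_1)/(50\pi)$. This works when $B(\alpha)$ exceeds a constant depending on $r$. For the remaining $\alpha$, enlarge $C_r$ and use a standard map with parameter greater than $4/3$, which has no invariant circles [M1]. ∎

## 5. Sufficiency of the convex Brjuno condition

We prove $1\Rightarrow2\Rightarrow3$ in Theorem B by running Kolmogorov's iteration on domains shaped by the norms $N_n$.

Fix a small $r>0$. Put $r_m=r(1+1/m)$, $\nu_m=40N_m+r_m|\cdot|$, and
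$$D_m=\{(\theta,I):\ |\xi\cdot\operatorname{Im}\theta|<\nu_m(\xi)\text{ for all }\xi\ne0,\ \ |I|<r_m\}.$$
For large $m$, the Hamiltonian is bounded and holomorphic on $D_m$. A holomorphic function $f(\theta)$ bounded by $M$ on $D_m$ has Fourier coefficients $|f_k|\le Me^{-\nu_m(k)}$.

One step passes from $m$ to $n=\lfloor3m/2\rfloor$. It uses a fixed number of intermediate domains, obtained by replacing $r_m$ with equally spaced numbers between $r_m$ and $r_n$. Since $r_m-r_n\ge c/m$, each Cauchy estimate or summation of a Fourier series costs at most a factor $m^C$.

Split a function as $f=\langle f\rangle+f^\flat+f^\sharp$, where $f^\flat$ contains the modes with $|k\cdot\omega|>e^{-n}$ and $f^\sharp$ contains the other nonzero modes. For the modes of $f^\sharp$, condition (CB) gives $N_m(k)-N_n(k)\ge n-m$. Hence, if $|f|\le M$ on one intermediate domain, then
$$|\partial_\omega^{-1}f^\flat|\le m^Ce^nM\ \text{ on the next one},\qquad|f^\sharp|\le m^Ce^{-40(n-m)}M\ \text{ on }D_n.\tag{5.1}$$

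Suppose that on $D_m$
$$H=\text{const}+a(\theta)+(\omega+b(\theta))\cdot I+\tfrac12I\cdot Q(\theta)I+O(|I|^3),\qquad|a|,|b|\le e^{-20m},$$
with fixed bounds on $H$ and $\langle Q\rangle^{-1}$. Define successively
$$u=-\partial_\omega^{-1}a^\flat,\qquad\xi=-\langle Q\rangle^{-1}\langle b+Q\nabla u\rangle,\qquad\tilde b=b+Q(\xi+\nabla u),\qquad v=\partial_\omega^{-1}\tilde b^\flat.$$
Then $\langle\tilde b\rangle=0$. By (5.1), for large $m$ these quantities and their first derivatives are at most $m^Ce^{2n-20m}\le e^{-16m}$.

Make the two symplectic substitutions
$$(\theta,I)\mapsto(\theta,I+\xi+\nabla u),\qquad(\theta,I)\mapsto\big(\theta+v,(1+Dv)^{-T}I\big).$$
The first replaces $a,b$ by $a^\sharp,\tilde b$, up to a constant and quadratic errors. The second subtracts $\partial_\omega v$ from the linear coefficient, again up to quadratic errors. Thus the new coefficients are
$$a_+=a^\sharp+O(m^Ce^{-32m}),\qquad b_+=\tilde b^\sharp+O(m^Ce^{-32m}).$$
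By (5.1), both are at most $e^{-30m}\le e^{-20n}$ on $D_n$.

The combined substitution maps $D_n$ into $D_m$, so the bound on $H$ is preserved. Its $C^1$ distance from the identity and the change in $Q$ are $O(m^Ce^{-16m})$. These errors are summable, so the bound on $\langle Q\rangle^{-1}$ persists.

Start with $m$ large, and then take complex $\varepsilon$ sufficiently small. The compositions converge uniformly on $\{|\operatorname{Im}\theta|<r,\ |I|<r\}$, and in the limit $a=b=0$. Every substitution is holomorphic in $\varepsilon$, real for real $\varepsilon$, and the identity at $\varepsilon=0$. This proves statement 2.

Apply statement 2 to $\omega\cdot I+\frac12|I|^2-\varepsilon V(\theta)$. The angular component $\theta+h$ of the parametrization solves (1.1). A translation of $\theta$, analytic in $\varepsilon$, makes $\langle h\rangle=0$. This proves statement 3. ∎

## 6. Necessity of the convex Brjuno condition

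### 6.1. Reduction to strong resonances

Put $W_J=2^{2^J}$ and define the finite sets
$$\mathcal S_J=\{k\in\mathbb Z^d\setminus\{0\}:\ W_J\le w(k)<W_{J+1},\ \ |k|\le w(k)^{3/2}\}.$$

**Lemma 3.** *Suppose that for every $r>0$ there are $J_0$ and seminorms $r|\cdot|\ge P_{J_0}\ge P_{J_0+1}\ge\cdots$ such that*
$$P_J(k)-P_{J+1}(k)\ge w(k)\qquad(k\in\mathcal S_J,\ J\ge J_0).$$
*Then $\omega$ is convex Brjuno.*

*Proof.* Let $E_n=\{k:w(k)\ge n,\ 0<|k|\le n^{3/2}\}$. Fix $r\le1$ and a large $J$, and consider $W_J\le n<W_{J+1}$.

Each $k\in E_n$ belongs to some $\mathcal S_I$ with $I\ge J$. The hypothesis then gives $w(k)\le|k|<W_{J+2}$. Thus $I\in\{J,J+1\}$, and
$$P_J(k)-P_{J+2}(k)\ge w(k).\tag{6.1}$$

We claim that the values of $w$ on the union of these $E_n$ can be covered by $d$ intervals of the form $[a,2a]$. Otherwise there are $k_0,\dots,k_d$, of length at most $W_J^3$, with
$$w(k_{i+1})>2w(k_i)\ge w(k_i)+W_J.$$
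By Cramer's rule they satisfy a nontrivial integer relation with coefficients at most $W_J^{3d}$ in absolute value. Take its scalar product with $\omega$ and isolate the first nonzero term. This gives $1\le dW_J^{3d}e^{-W_J}$, which is false for large $J$.

Put $t_n=1/\min_{E_n}w$, with $t_n=0$ if $E_n$ is empty. If this minimum lies in $[a,2a]$, then $n\le2a$ and $t_n\le1/a$. Hence
$$s_n:=\sum_{n\le l<W_{J+1}}t_l\le2d.$$
It follows that
$$M_n=2d(P_{J+1}+P_{J+2})+s_n(P_J-P_{J+2})$$
is a seminorm bounded by $4dr|\cdot|$. We have $M_n-M_{n+1}\ge t_n(P_J-P_{J+2})$, including when $n+1=W_{J+1}$. By (6.1), this difference is at least $1$ on $E_n$.

For $r=2^{-i}$, $i\ge1$, we obtain sequences $M_n^{(i)}$ defined for $n\ge n_i$, and we may assume that $n_i$ increases strictly. Extend each sequence constantly to $n<n_i$, and replace it by zero for $n>n_{i+1}$. The norms
$$N_n=\sum_iM_n^{(i)}+\Big(\max(n_1-n,0)+\sum_{l\ge n}l^{-3/2}\Big)|\cdot|$$
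decrease to zero and satisfy (CB). The last term handles $n<n_1$ and $|k|>n^{3/2}$. ∎

We now assume statement 3 of Theorem B and construct the seminorms of Lemma 3 from Lindstedt coefficients.

### 6.2. A series with positive coefficients

Fix $r>0$ and a unit vector $\mathbf e$. Let $\mathcal K$ be the closed cone with axis $\mathbf e$ and half-angle $30^\circ$, and put $\Gamma=(\mathcal K\cap\mathbb Z^d)\setminus\{0\}$. Then
$$\xi\cdot\eta\ge\tfrac12|\xi||\eta|\qquad(\xi,\eta\in\mathcal K).$$
Constants denoted by $C$ may now depend on $r,\mathbf e,\omega$. Write $z^k=e^{ik\cdot\theta}$, and put
$$F=\sum_{k\in\Gamma}e^{-r|k|}z^k,\qquad V_t=e^{it}F+e^{-it}\overline F\quad(t\in\mathbb R).$$

By induction in (1.1), the Lindstedt coefficient $h_n(t)$ of $V_t$ is a trigonometric polynomial in $t$ of degree at most $n$. The coefficients $h_n^+$ of $e^{int}$ solve the Lindstedt recursion for the complex potential $F$.

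By Baire's theorem, $\sup|h_n(t)|\le C^n$ for all $n$ and all $t$ in some interval. The coefficients of a trigonometric polynomial of degree $n$ are at most $C^n$ times its supremum on a fixed interval. Thus $\sup|h_n^+|\le C^n$, with a larger $C$.

Fix a small $\varepsilon>0$ and put $a=i\sum_n\varepsilon^nh_n^+$. Its Fourier coefficients are bounded and satisfy
$$(m\cdot\omega)^2a_m=\varepsilon\sum_{k\in\Gamma}e^{-r|k|}\,k\,[z^ke^{k\cdot a}]_m,\tag{6.2}$$
where $[\,\cdot\,]_m$ denotes the coefficient of $z^m$. Induction on the order in $\varepsilon$ shows that $a$ is supported on $\Gamma$ and that $a_m\in\mathcal K$.

Set $A=\frac12\mathbf e\cdot a$ and $G=Fe^A$. These series have nonnegative coefficients. For $k\in\Gamma$ we have $k\cdot a_m\ge A_m$ and $\mathbf e\cdot k\ge\frac12$. So (6.2) gives
$$(m\cdot\omega)^2A_m\ge\tfrac\varepsilon4G_m.\tag{6.3}$$
Apply the derivation $z^m\mapsto(\mathbf e\cdot m)z^m$ to $G=Fe^A$ and keep just one term. For $m,m'\in\Gamma$, this yields
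$$\mathbf e\cdot(m+m')\,G_{m+m'}\ge(\mathbf e\cdot m')A_{m'}G_m\ge\frac{\varepsilon\,(\mathbf e\cdot m')}{4(m'\cdot\omega)^2}G_mG_{m'}.$$
Put $\ell(m)=-\log G_m$. The last inequality, (6.3), and $G_m\ge e^{-r|m|}$ imply
$$-C\log(2|m|)\le\ell(m)\le r|m|,\tag{6.4}$$
$$\ell(m+m')\le\ell(m)+\ell(m')-2w(m')+C\log(2|m+m'|).\tag{6.5}$$

For a sufficiently large $C'$ and all $n\ge1$,
$$\ell(nm)+C'\sqrt{n|m|}\le n\big(\ell(m)+C'\sqrt{|m|}\big).\tag{6.6}$$
To see this, split $n=n_1+n_2$ into nearly equal parts and use induction. The inequality $\sqrt{n_1}+\sqrt{n_2}-\sqrt n\ge c\sqrt n$ absorbs the logarithm in (6.5).

Let $m\in\Gamma\cap\mathcal S_J$, with $J\ge J_0$ and $J_0$ large, and set $\gamma(m)=\ell(m)-\frac12w(m)$. Apply (6.5) with $m'=m$, and then (6.6) to $2m$. Since $\sqrt{|m|}\le w(m)^{3/4}$, we obtain
$$\ell(2nm)\le2n\,\gamma(m)\qquad(n\ge1).\tag{6.7}$$
Letting $n\to\infty$ and using (6.4) shows that $\gamma(m)\ge0$.

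### 6.3. Constructing the seminorms

For $J\ge J_0$ and $\xi\in\mathcal K$, define
$$p_J(\xi)=\min\Big\{r|\eta|+\sum_m\lambda_m\gamma(m):\ \xi=\eta+\sum_m\lambda_mm,\ \ \eta\in\mathcal K,\ \ \lambda_m\ge0\Big\},$$
where $m$ ranges over $\Gamma\cap\bigcup_{J_0\le I\le J-2}\mathcal S_I$. All these $m$ have length at most $W_J^{3/4}$. The functions $p_J$ are convex, positively homogeneous and nonincreasing in $J$, and $0\le p_J\le r|\cdot|$.

Let $k\in\Gamma\cap\mathcal S_J$, and take a minimizer for $p_J(k)$. With $\eta$ fixed, the problem is a linear program with $d$ equality constraints. So we may assume that at most $d$ of the $\lambda_m$ are nonzero.

Round each $\lambda_m$ down to an even integer, and add the discarded parts to $\eta$. The new remainder lies in $\Gamma\cup\{0\}$ and has length at most $|\eta|+2dW_J^{3/4}$. We have now written $k$ as a sum of at most $d+1$ elements of $\Gamma$. By (6.4), (6.5) and (6.7),
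$$\ell(k)\le p_J(k)+2drW_J^{3/4}+C\log(2|k|)\le p_J(k)+\tfrac14w(k),$$
provided $J_0$ is large. On the other hand, $p_{J+2}(k)\le\gamma(k)$ by definition. Hence
$$p_J(k)-p_{J+2}(k)\ge\tfrac14w(k).\tag{6.8}$$

For $\xi\in\mathbb R^d$, put
$$\tilde p_J(\xi)=\inf_{\eta\in\mathcal K}\big(p_J(\eta)+5r|\xi-\eta|\big).$$
These functions are sublinear and nonincreasing in $J$, and they lie between $0$ and $5r|\cdot|$.

They agree with $p_J$ on the cone of half-angle $15^\circ$. Indeed, the ball of radius $\frac14$ about a unit vector $\xi$ of that cone lies in $\mathcal K$, and $0\le p_J\le5r/4$ on this ball. So $p_J$ has a subgradient of length at most $5r$ at $\xi$, which gives $\tilde p_J(\xi)=p_J(\xi)$.

Choose finitely many axes $\mathbf e$ whose $15^\circ$ cones cover $\mathbb R^d$, and a common $J_0$. Set
$$P_J(\xi)=4\sum_{\mathbf e}\sum_\pm\big(\tilde p_J^{\,\mathbf e}+\tilde p_{J+1}^{\,\mathbf e}\big)(\pm\xi).$$
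These seminorms are nonincreasing and bounded by $C_dr|\cdot|$, where $C_d$ depends only on $d$. By (6.8), $P_J-P_{J+1}\ge w$ on $\mathcal S_J$. Since $r$ was arbitrary, Lemma 3 applies. This completes the proof of Theorem B. ∎

## 7. Proof of Theorem C

Let $T_n=\min\{|k|:w(k)\ge n\}$. Then
$$\sum_{n\ge1}\frac1{T_n}=\int_1^\infty\Big\lfloor\max_{0<|k|\le K}w(k)\Big\rfloor\frac{dK}{K^2}.$$
Under (BR), the norms $N_n=\big(\sum_{l\ge n}1/T_l\big)|\cdot|$ therefore satisfy (CB).

Let $d=2$, and let $\mathbf e$ be a unit vector orthogonal to $\omega$. A vector realizing $T_n$ has the form $\pm T_n\mathbf e+O(e^{-n})$. So (CB) gives
$$1\le T_n\big(N_n(\mathbf e)-N_{n+1}(\mathbf e)\big)+O(e^{-n}).$$
Dividing by $T_n$ and summing proves (BR).

Now let $d\ge3$. Divide the positive integers into consecutive groups, the $i$-th having $M_i=\lceil\sqrt i\rceil$ elements. Put $\beta_j=i^{-3/2}$ for $j$ in group $i$. Then $\sum_j\beta_j=\infty$. We construct $\omega$, primitive vectors $k_j$ with $|k_{j+1}|\ge2|k_j|$, and increasing integers $J_j$ such that:

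* **(a)** $w(k_j)=\beta_j|k_j|+O(1)$, and this is comparable to $W_{J_j}^{3/2}$;
* **(b)** $w(l)\le\sqrt{|l|}+O(1)$ unless $l$ is a multiple of some $k_j$;
* **(c)** within group $i$, the lines $\mathbb Rk_j$ make pairwise angles of at least $1/(2M_i)$.

**Construction.** Start from any Diophantine vector. At step $j$, in group $i$, let $\omega'$ be the current Diophantine vector. Since $\dim(\omega')^\perp\ge2$, there is a unit vector $\mathbf e\perp\omega'$ making an angle of at least $1/M_i$ with each earlier line of the group.

Take $J_j$ very large, and put $K=W_{J_j}^{3/2}/\beta_j$. Choose a primitive vector $k_j=K\mathbf e+O(\sqrt K)$. This is possible because, by inclusion–exclusion, every interval of length $C\sqrt{|a|}$ contains an integer coprime to a given integer $a\ne0$.

The hyperplane $\{x:k_j\cdot x=e^{-\beta_j|k_j|}\}$ contains a ball $D$ of radius $1/K$ within distance $O(K^{-1/2})$ of $\omega'$. If $l\notin\mathbb Zk_j$, the gradient of $l\cdot x$ along this hyperplane has length at least $1/|k_j|$. The proportion of $D$ on which $|l\cdot x|<s$ is therefore at most $CK^2s$.

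By Borel–Cantelli, almost every point of $D$ is Diophantine. For large $K$, the same estimate lets us choose a Diophantine $\omega''\in D$ with
$$|l\cdot\omega''|\ge e^{-\sqrt{|l|}}\qquad\text{for all }l\notin\mathbb Zk_j\text{ with }|l|>(\log K)^3.$$
Since $\omega'$ is Diophantine, taking $K$ large also ensures that
$$\Big|\frac{l\cdot\omega''}{l\cdot\omega'}-1\Big|\le2^{-j-2}\qquad\big(0<|l|\le(\log K)^3\big),$$
and that this range includes all the earlier $k_{j'}$. Continue with $\omega''$. The vectors converge to a rationally independent $\omega$ satisfying (a)–(c).

**Failure of (BR).** The interval $[|k_j|,2|k_j|]$ contributes at least $w(k_j)/(2|k_j|)$ to the integral. These contributions have infinite sum by (a).

**Verification of (CB).** By (a) and (b), for large $J$ the set $\mathcal S_J$ is empty unless $J=J_j$ for some $j$. In that case it consists of multiples of $k_j$. Put $\mathbf e_j=k_j/|k_j|$. By (c), $|\mathbf e_j\cdot\mathbf e_{j'}|\le1-c/i$ for distinct $j,j'$ in group $i$.

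Given $r>0$, we define $P_J$ as the support functions of a decreasing sequence of symmetric convex bodies. Begin at a sufficiently late group with the ball of radius $r$. Suppose that the body at the start of group $i$ is a ball of radius $\rho\ge r/2$. For each $j$ in the group, on passing from $J_j$ to $J_j+1$, intersect the body with the slab
$$|\mathbf e_j\cdot y|\le\rho-2i^{-3/2}.$$
Since $c\rho/i\ge2i^{-3/2}$ for large $i$, the point $\rho\mathbf e_j$ survives all earlier cuts of the group. Therefore
$$P_{J_j}(k_j)-P_{J_j+1}(k_j)\ge2\beta_j|k_j|\ge w(k_j).$$
The required inequality for multiples of $k_j$ follows by homogeneity.

After the last cut of the group, replace the body by the smaller ball of radius $\rho-2i^{-3/2}$. Since $\sum i^{-3/2}<\infty$, the radii stay above $r/2$ if we start late enough. Lemma 3 now shows that $\omega$ is convex Brjuno. ∎
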